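# Compressible Gravity-Capillary Waves on Deep Water: Incompressible and Zero-Surface-Tension Limits for Ill-Prepared Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the incompressible limit of the three-dimensional free-surface Euler equations on deep water, with gravity, surface tension and vorticity, for ill-prepared initial data. The data are smooth, localized and of arbitrary size. If $\lambda$ is the Mach number, the initial acceleration and the Rayleigh–Taylor coefficient have size $1/\lambda$, and the latter may be negative. The solutions exist and stay bounded in Sobolev spaces on every time interval on which the incompressible flow is smooth, and they converge to it at explicit rates. The surface tension $\sigma$ may tend to zero with $\lambda$, provided that $\sigma\gtrsim\lambda$ and the limit flow satisfies the Rayleigh–Taylor sign condition. The power of $\lambda$ in this restriction is optimal: for $\sigma=\lambda^{1+\epsilon}$, uniform bounds can fail before time $\lambda$.

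## 1 Introduction

A compressible liquid of infinite depth fills the region $\Omega_t=\{x\in\mathbb R^3:x_3<\psi(t,x')\}$, where $x'=(x_1,x_2)$. Its velocity $u$, density $\rho$ and pressure $p$ obey
$$
\begin{cases}
\rho D_tu=-\nabla p-\rho ge_3,\qquad D_t\rho+\rho\operatorname{div}u=0&\text{in }\Omega_t,\\
\partial_t\psi=u\cdot N,\qquad p=\sigma\mathcal H(\psi)&\text{on }\Sigma_t=\partial\Omega_t .
\end{cases}\tag{1.1}
$$
Here $D_t=\partial_t+u\cdot\nabla$, $g\ge0$, $0<\sigma\le1$, $\bar\nabla=(\partial_1,\partial_2)$, $N=(-\bar\nabla\psi,1)$, and $\mathcal H(\psi)=-\bar\nabla\cdot(\bar\nabla\psi/|N|)$. The flow may have vorticity.

### 1.1 The equation of state and the modified enthalpy

Fix a smooth function $\varrho>0$ on an interval $(-s_0,\infty)$, $s_0>0$, with $\varrho'>0$ and $\varrho(0)=\varrho'(0)=1$. In terms of the enthalpy $h$, the equation of state with Mach number $\lambda$ is
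$$\rho=\varrho(\lambda^2h),\qquad p=\int_0^h\varrho(\lambda^2s)\,ds .$$
The Tait laws are examples. We write the inverse of the second relation as $h=\mathfrak h(p)=p+O(\lambda^2p^2)$. With $\mathcal F=\log\varrho$ and $\check h=h+gx_3$, system (1.1) becomes
$$
\begin{cases}
D_tu+\nabla\check h=0,\qquad \lambda^2\mathcal F'(\lambda^2h)D_th+\operatorname{div}u=0&\text{in }\Omega_t,\\
\partial_t\psi=u\cdot N,\qquad h=\mathfrak h(\sigma\mathcal H(\psi))&\text{on }\Sigma_t .
\end{cases}\tag{1.2}
$$
The stratified state of rest is $(u,\check h,\psi)=0$. An *$H^k$-solution* is a solution $(u,\check h,\psi)$ that is continuous in time with values in $H^k$ and is at rest below some depth. Smooth data are *compatible* if all material derivatives of $h-\mathfrak h(\sigma\mathcal H)$, computed from the other equations, vanish on the initial surface.

### 1.2 Ill-prepared data and the limit system

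A *profile* is a triple $(u_0,r_0,\psi_0)$ of smooth, compactly supported functions such that
$$\Delta^jr_0=\Delta^j\operatorname{div}u_0=0\quad\text{on }\Sigma_*=\{x_3=\psi_0\}\qquad(j\ge0).$$
These are the compatibility conditions of linear acoustics. We let $\lambda\to0$, allow $\sigma$ to depend on $\lambda$, and make two assumptions.

**(H1)** The data $(u,\lambda\check h,\psi)|_{t=0}=(u_0^\lambda,r_0^\lambda,\psi_0^\lambda)$ are smooth, compatible and supported in a fixed ball. They differ from a profile by $O(\lambda)$ in every $H^k$.

Every profile is attained by such data (Appendix A). They are ill-prepared: in general $\operatorname{div}u\sim1$ and $\partial_tu\sim1/\lambda$ at $t=0$. If $\psi_0=0$ and $u_0,r_0$ vanish near the surface, the profile is itself compatible for every $\lambda$.

In $\Omega_*=\{x_3<\psi_0\}$ write $u_0=w_0+\nabla\phi_0$, where $\Delta\phi_0=\operatorname{div}u_0$, $\phi_0|_{\Sigma_*}=0$ and $\nabla\phi_0\in L^2$. The limit system is
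$$
\begin{cases}
\partial_tw+w\cdot\nabla w+\nabla P=0,\qquad\operatorname{div}w=0&\text{in }\{x_3<\eta\},\\
\partial_t\eta=w\cdot N,\qquad P=g\eta+\sigma\mathcal H(\eta)&\text{on }\{x_3=\eta\},
\end{cases}\tag{1.3}
$$
with data $(w_0,\psi_0)$. Its Rayleigh–Taylor coefficient is $\mathfrak a=g-\partial_3P|_{x_3=\eta}$.

**(H2)** System (1.3) has a solution on $[0,T]$ such that $w$, $\eta$ and all their derivatives are bounded in $L^\infty_tL^2$, uniformly in $\lambda$. For some $c_0>0$ and each $\lambda$, either $\sigma\ge c_0$ or $\mathfrak a\ge c_0$.

This is a hypothesis on the incompressible problem alone, and $T$ need not be small. For the local theory of that problem see [2, 4] for irrotational flows, [6, 28] for rotational flows in bounded domains, and [9, 34] for rotational flows on deep water.

### 1.3 A review of earlier results

In fixed domains, the incompressible limit for well-prepared data goes back to Ebin [8], Klainerman–Majda [16] and Schochet [27]. Ill-prepared data were treated by Ukai [31] in the whole space, Isozaki [14] in exterior domains and Iguchi [13] in a half-space. See [1, 25] for non-isentropic flows.

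For a liquid with a free surface and a fixed Mach number, well-posedness is due to Lindblad [18], Trakhinin [30] and Coutand–Hole–Shkoller [5]; see [23] for a recent Hadamard theory. The incompressible limit was obtained by Lindblad–Luo [19], Luo [21] and Disconzi–Luo [7], assuming that high-order time derivatives are bounded initially. Related results appear in [11, 32, 33].

The closest work is that of Luo and Zhang [22]. They take the joint limit $\lambda,\sigma\to0$ in finite depth, assuming that two time derivatives of the velocity are bounded initially. They mention ill-prepared data as an open direction, and they also point out the difficulty that stratification causes in infinite depth. For viscous fluids, Masmoudi–Rousset–Sun [24] allow an acoustic part of size $\lambda^{1/2}$. We know of no earlier result for the free-surface Euler equations with an acoustic part of order one.

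### 1.4 The aim of this paper

We remove the preparation of the data on deep water, and we determine how fast the surface tension may vanish once it is removed. In the prepared regime of [22], the limits in $\lambda$ and $\sigma$ are independent. For ill-prepared data they are not.

### 1.5 The main results

**Theorem 1.1 (Incompressible and zero-surface-tension limits).** *Assume (H1), (H2) and $c_0\lambda\le\sigma\le1$. For every sufficiently large integer $k$ there are $\lambda_k,C_k>0$ such that, for $\lambda\le\lambda_k$, system (1.2) has a unique $H^k$-solution on $[0,T]$, and*
$$
\|u-w-\nabla\phi^\lambda\|_{H^k(\Omega_t)}+\lambda\|\check h+\partial_t\phi^\lambda\|_{H^k(\Omega_t)}\le C_k\lambda^{1/2},\qquad
\|\psi-\eta\|_{H^k}\le C_k\lambda\log\frac1\lambda .\tag{1.4}
$$
*Here $\phi^\lambda$ is the acoustic corrector of Lemma 3.2, and $w,\phi^\lambda$ are extended smoothly across $x_3=\eta$. In particular, $(u,\lambda\check h,\psi)$ is bounded in $H^k$ uniformly in $\lambda$ and $\sigma$, and*
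$$\|(u-w,\lambda\check h)(t)\|_{W^{k-2,\infty}(\Omega_t)}\le C_k(1+t/\lambda)^{-1/2}.$$

No sign condition is imposed on the compressible solution. If $\sigma\to0$, then by (H2) and the Arzelà–Ascoli theorem, $(w,\eta)$ converges locally along subsequences to a solution of (1.3) with $\sigma=0$. Thus (1.4) gives the double limit.

**Theorem 1.2 (Sharpness of $\sigma\gtrsim\lambda$).** *Let $g>0$, $\epsilon>0$ and $\sigma=\lambda^{1+\epsilon}$. There are an integer $k$ and data satisfying (H1) and (H2), with $w=0$ and $\eta=0$, such that*
$$\inf\ \sup_{0\le t\le\lambda}\|(u,\lambda\check h,\psi)(t)\|_{H^k}\longrightarrow\infty\qquad\text{as }\lambda\to0 .$$
*The infimum is over all $H^k$-solutions on $[0,\lambda]$ with these data, and is $+\infty$ if there is none.*

**Remark 1.3.** The solution in Theorem 1.1 is at rest for $x_3\le-3T/\lambda$, so the theorem also applies with a flat bottom at any greater depth. A bottom at a fixed depth confines the sound, and that case is not covered here. We also make no attempt to minimize the regularity of the data.

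### Notation

- $\tau=t/\lambda$, $\partial=(\partial_\tau,\nabla)$ and $\Lambda=\log(1/\lambda)$. A dot denotes $\partial_t$. The parameter $\lambda$ is always small. Unless stated otherwise, constants are independent of $\lambda$ and $\sigma$.
- $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$ in the fluid, while $|\cdot|_s$ and $\langle\cdot,\cdot\rangle$ refer to $H^s(\mathbb R^2)$ and $L^2(\mathbb R^2)$. The outer unit normal is $\mathbf n$, and $f^\psi=f(t,x',\psi(t,x'))$.
- $\mathcal D=\{0\le t\le T,\ x_3<\eta\}$. Functions on $\mathcal D$ are extended upwards by Seeley's reflection operator.
- $f=O_p(\delta)$ means $\|\partial^\alpha f\|_{L^p(0,T;L^2)}\le C_\alpha\delta$ for all $\alpha$, in the fluid or on $\mathbb R^2$. We have $O_\infty(\delta)\subset O_2(\delta)\subset O_1(\delta)$ and $O_p(\delta)\subset O_\infty(\lambda^{-1/p}\delta)$.
- A *strip* is a set $\{x_3>-L\}$ with $L$ independent of $\lambda$. A function is *flat* if it vanishes to infinite order at $t=0$; it is then extended by zero to $t<0$.
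- $\chi$ is smooth, equals $1$ on $[-1,\infty)$ and vanishes on $(-\infty,-2]$. We put $\chi_1(x_3)=\chi(x_3/L_1)$ with $L_1$ large and fixed.

## 2 An outline of the method

### 2.1 The action of sound on the surface

The sound wave adds a term $\lambda^{-1}A(t/\lambda)$ to the Rayleigh–Taylor coefficient. As a guide, a surface disturbance of frequency $\xi$ behaves like a solution of
$$\ddot\zeta+|\xi|\big(\sigma|\xi|^2+\mathfrak a+\lambda^{-1}A(t/\lambda)\big)\zeta=0 .$$
There are two dangers. While $A<0$, the surface is Rayleigh–Taylor unstable, and the amplification during the initial layer is $\exp(c(\lambda/\sigma)^{1/4})$. This is the mechanism of Theorem 1.2. If $A$ keeps oscillating, there is also a Faraday resonance; see [15] for its analogue for gravity waves.

On deep water the sound escapes, and $\int|A|\,d\tau\lesssim\Lambda$. In Section 4 we deduce that the linearized flow amplifies by at most a power of $1/\lambda$ when $\sigma\gtrsim\lambda$. At frequencies above $1/\lambda$, surface tension dominates. At lower frequencies we remove the oscillating coefficient by a normal form modelled on Kapitza's treatment of the vibrated pendulum.

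### 2.2 From polynomial losses to uniform bounds

A polynomial loss is harmless once we have an approximate solution with residual $O(\lambda^M)$ for every $M$. We build one in Section 5 by alternating between an acoustic problem and the linearized incompressible problem. Each round gains a power of $\lambda$, because the sound is small near the surface. The necessary decay estimates, in Section 3, use the multipliers of Rellich and Morawetz [26]. A Nash–Moser iteration then gives the exact solution.

Pairing high-order approximations with crude stability estimates is a familiar strategy; see Grenier [10] and Texier–Zumbrun [29]. Our Lagrangian linearization is in the spirit of Lindblad [18], and its pressure variable is Alinhac's good unknown [3].

## 3 Decay estimates for the acoustic waves

The hypotheses of Theorem 1.1 are in force in Sections 3–6. We replace $gx_3$ in (1.2) by a potential $\mathcal G(x_3)$, so that $h=\check h-\mathcal G$. This potential equals $gx_3$ for $x_3\ge-3T/\lambda$, is constant for $x_3\le-6T/\lambda$, and satisfies $\mathcal G^{(j)}=O(\lambda^{j-1})$. The change is undone in Section 6.3. Set
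$$c(x_3)=\mathcal F'(-\lambda^2\mathcal G)^{-1/2},\qquad\Box=c^{-2}\partial_\tau^2-\Delta ,$$
so that $\partial_3^j(c-1)=O(\lambda^{j+1})$.

### 3.1 The leading wave

**Lemma 3.1.** *Let $\Phi_{ss}=\Delta\Phi$ in $\Omega_*$, with $\Phi=0$ on $\Sigma_*$ and $(\Phi,\Phi_s)|_{s=0}=(\phi_0,-r_0)$. Then $\Phi_s$ is supported in $|x|\le C+|s|$. Each derivative of $\Phi$, of order zero or more, is $O(1)$ in $L^2$, $O(\langle s\rangle^{-1})$ in $L^2$ of every strip, and $O(\langle s\rangle^{-1/2})$ in $L^\infty$.*

*Proof.* The data of $\Phi_s$ are compactly supported, which gives the first claim. Outside a ball, $\phi_0$ is harmonic and vanishes on a plane, so odd reflection gives $\nabla^\alpha\phi_0=O(|x|^{-2-|\alpha|})$.

Let $f=\partial_s^j\Phi$, and move the origin so far up the $x_3$-axis that $x\cdot\mathbf n\le0$ on $\Sigma_*$. For $s\ge0$, Morawetz's multiplier $(s^2+|x|^2)f_s+2s\,x\cdot\nabla f+2sf$ gives
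$$\frac d{ds}\int_{\Omega_*}\Big(\tfrac12(s^2+|x|^2)|\nabla_{s,x}f|^2+2sf_s(x\cdot\nabla f+f)-f^2\Big)=s\int_{\Sigma_*}(x\cdot\mathbf n)|\partial_{\mathbf n}f|^2\le0 .$$
Extend $f$ by zero. The integral on the left is comparable, uniformly in $s$, to the sum of the squared $L^2(\mathbb R^3)$ norms of
$$f,\qquad sf_s+x\cdot\nabla f,\qquad s\nabla f+xf_s,\qquad x\times\nabla f;$$
see [12, §6.3]. These norms are therefore bounded, and so is the energy. Let $s\ge1$.

The third component of $s\nabla f+xf_s$ shows that $\partial_3f=O(1/s)$ in $L^2$ of a strip. By Poincaré's inequality, the same holds for $f$.

The second and third quantities give $\|\nabla f\|_{L^2(|x|<s/2)}\lesssim1/s$. Hence $\|f\|_{L^6(|x|<s/2)}\lesssim1/s$ and $\|f\|_{L^4(|x|<s/2)}\lesssim s^{-3/4}$. Outside this ball, Ladyzhenskaya's inequality on spheres gives
$$\int_{|x|>s/2}f^4\lesssim\sup_{R>s/2}\|f(R\,\cdot)\|_{L^2(S^2)}^2\,\big(\|f\|^2+\|x\times\nabla f\|^2\big)\lesssim s^{-2}\|f\|\,\|\nabla f\|\lesssim s^{-2}.$$
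Since $\Delta\partial_s^j\Phi=\partial_s^{j+2}\Phi$, the Dirichlet elliptic estimates in $L^2$ and $L^4$ transfer these bounds to all spatial derivatives. Sobolev embedding gives the $L^\infty$ bound. ∎

Stratification shifts the phase of this wave by $O(1)$ over the time $T$. We compensate by a change of variables that is, to first order, the passage to a uniformly accelerated frame. With $a=\frac12g\mathcal F''(0)$, define on $\mathcal D$
$$\phi^\lambda(t,x)=\Phi\Big(\tau c(x_3),\ x',\ x_3+\tfrac a2t^2+\chi_1(x_3)\big(\psi_0-\eta-\tfrac a2t^2\big)\Big).$$
For $L_1$ large, the spatial argument is a diffeomorphism from $\{x_3<\eta\}$ onto $\Omega_*$.

**Lemma 3.2.** *We have $(\phi^\lambda)^\eta=0$ and $\phi^\lambda|_{t=0}=\phi_0$. Each $\partial^\alpha\phi^\lambda$ is $O(1)$ in $L^2$, $O(\langle\tau\rangle^{-1})$ in $L^2$ of every strip, and $O(\langle\tau\rangle^{-1/2})$ in $L^\infty$. Moreover, $\Box\phi^\lambda$ is the sum of an $O_\infty(\lambda^2)$ term and an $O_\infty(\lambda)$ term supported in a strip.*

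*Proof.* The first two claims are clear. The change of variables has bounded derivatives and $|\tau c-\tau|\le C$. The decay bounds therefore follow from Lemma 3.1 and Sobolev's inequality in $s$.

In a strip, the Jacobian matrix of the change of variables differs from the identity by $O(t+\lambda)$, together with its derivatives. There $\Box\phi^\lambda=O(\lambda\langle\tau\rangle\cdot\langle\tau\rangle^{-1})$. Below the support of $\chi_1$, the chain rule gives
$$\Box\phi^\lambda=2\tau(a\lambda^2/c-c')\,\partial_3\Phi_s+O_\infty(\lambda^2).$$
On the support of $\Phi_s$ we have $x_3\ge-3T/\lambda$, so $c'=a\lambda^2+O(\lambda^3)$. The first term is thus $O_\infty(\lambda^2)$ as well. ∎

### 3.2 The inhomogeneous problem

We use two classes, the first for acoustic corrections and the second for their sources.

- $\phi\in\mathbf F(\delta)$ means $\partial\phi=O_\infty(\delta)$ and $\langle x_3\rangle^{-2}\phi=O_2(\lambda^{1/2}\delta)$.
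- $(F,f)\in\mathbf F^*(\delta)$ means $F=F_1+F_2$, where $F_1=O_1(\lambda\delta)$ and $F_2=O_2(\lambda^{1/2}\delta)$ is supported in a strip, and $f=O_2(\lambda^{1/2}\delta)$ on $\mathbb R^2$.

**Lemma 3.3.** *If $(F,f)\in\mathbf F^*(\delta)$ is flat, the flat solution of $\Box\phi=F$ in $\mathcal D$, $\phi^\eta=f$, belongs to $\mathbf F(\delta)$.*

*Proof.* The boundary is timelike, so a smooth flat solution exists. Subtracting $\chi_1f$ and rescaling, we may assume $f=0$ and $\delta=1$. We integrate with respect to $\tau\in[0,T/\lambda]$. Then all derivatives of $F_1$ are bounded in $L^1_\tau L^2$, and all derivatives of $F$ and $F_2$ are bounded in $L^2_\tau L^2$.

The field $\mathcal T=\partial_\tau+\lambda\dot\eta\,\partial_3$ is tangent to the boundary. Choose $L$ so that $z=L-x_3\ge1$ in $\mathcal D$, and put
$$\phi_j=\mathcal T^j\phi,\qquad E_j=\sum_{i\le j}\|\partial\phi_i\|^2,\qquad S_j=\sup_\tau E_j^{1/2},\qquad I_j=\sum_{i\le j}\|z^{-2}\phi_i\|_{L^2_\tau L^2}.$$
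By the equation and elliptic regularity, $E_j^{1/2}$ controls all derivatives of $\phi$ of orders $1,\dots,j+1$, up to norms of $F$. The commutator $[\Box,\mathcal T]$ has coefficients $O(\lambda)$ and no term of order zero. Hence $\Box\phi_j-\mathcal T^jF$ is $O(\lambda E_j^{1/2})$ in $L^2$, plus a term bounded in $L^1_\tau L^2$.

Multiply by $\mathcal T\phi_j$, which vanishes on the boundary. In the term containing $F_2$, move $\mathcal T$ onto $F_2$. This gives $E_j\lesssim\lambda\int_0^\tau E_j+S_j+I_j$, and Grönwall's inequality yields $S_j^2\lesssim S_j+I_j$.

Next let $\mathcal M=(1-z^{-1})\partial_z+\frac12z^{-2}$. For $\varphi$ vanishing on the boundary,
$$
\begin{aligned}
(\Box\varphi,\mathcal M\varphi)={}&\frac d{d\tau}(c^{-2}\varphi_\tau,\mathcal M\varphi)+\int\Big(z^{-2}\varphi_z^2-\tfrac32z^{-4}\varphi^2+O(\lambda^2)\varphi_\tau^2\Big)\\
&+\frac12\int_{\mathbb R^2}(1-z^{-1})\big(|N|^2-\lambda^2c^{-2}\dot\eta^2\big)\varphi_z^2\,dx' .
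\end{aligned}
$$
The boundary term is nonnegative. Hardy's inequalities give $\int z^{-2}\varphi_z^2\ge\frac94\int z^{-4}\varphi^2$ and $\|\mathcal M\varphi\|\lesssim\|\varphi_z\|$. Take $\varphi=\phi_i$ for $i\le j$, and move $\mathcal M$ onto $F_2$. We obtain $I_j^2\lesssim S_j^2+S_j+I_j$. Together the two inequalities give $S_j+I_j\lesssim1$.

Finally, $\Delta\phi_j-c^{-2}\phi_{j+2}$ is now bounded in $L^2_\tau H^k$ for every $k$. Elliptic regularity with the weight $z^{-2}$ bounds all derivatives of $z^{-2}\phi$ in $L^2_\tau L^2$. ∎

## 4 Energy estimates for the linearized system

### 4.1 The Lagrangian formulation

Let $X(t,\cdot):\mathbb R^3_-\to\Omega_t$ be the flow map, starting from $X(0,y)=(y',y_3+\psi_0^\lambda(y'))$. Let $J=\det DX$, and let $\rho_0(y)$ be the initial density. Then $\rho=\rho_0/J$ and $h=\lambda^{-2}\varrho^{-1}(\rho)$ are functions of $X$. The system reads $\mathcal P(X)=0$, where
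$$\mathcal P_1=DX^\top\ddot X+\nabla_y\big(h+\mathcal G(X_3)\big),\qquad\mathcal P_2=\big(h-\mathfrak h(\sigma\mathcal H)\big)\big|_{y_3=0}.$$

Write a variation of $X$ as $Y=DX\,z$ with $z=Z/\rho_0$, and define
$$G=\frac{DX^\top DX}{\rho_0},\qquad\Theta=\frac{DX^\top D\dot X-D\dot X^\top DX}{\rho_0},\qquad m=\lambda^2\rho_0\mathcal F'(\lambda^2h),$$
$$q=-m^{-1}\operatorname{div}Z,\qquad\zeta=Z_3|_{y_3=0}.$$
The variation of $J$ is $\operatorname{div}(Jz)$, so that of $h$ is $z\cdot\nabla h+q$. On the surface, split $Y=Y^{\rm tan}+Y_n\mathbf n$. Then $\zeta=\rho\,\mathsf j\,Y_n$, where $\mathsf j\,dy'=dS$. The variation of $\mathcal H$ is $Y^{\rm tan}\cdot\nabla\mathcal H-(\Delta_\Sigma+|\mathrm{II}|^2)Y_n$, with $\mathrm{II}$ the second fundamental form. Consequently,
$$
\begin{aligned}
\mathcal P_1'(X)Y&=\partial_t(G\dot Z)+\Theta\dot Z+\nabla q+\mathcal L_z\mathcal P_1,\\
\mathcal P_2'(X)Y&=q-\mathcal A\zeta+Y^{\rm tan}\cdot\nabla\mathcal P_2+\sigma\big(\mathfrak h'(\sigma\mathcal H)-\rho^{-1}\big)(\Delta_\Sigma+|\mathrm{II}|^2)Y_n .
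\end{aligned}\tag{4.1}
$$
Here $\mathcal L_z$ is the Lie derivative of one-forms, and $\mathcal A=\sigma\mathcal A_0+\mathsf a$ is the symmetric operator given by
$$\langle\mathcal A_0\zeta,\zeta\rangle=\int_\Sigma\big(|\nabla_\Sigma Y_n|^2-|\mathrm{II}|^2Y_n^2\big)dS,\qquad\mathsf a=-\frac{\partial_{\mathbf n}h}{\rho\,\mathsf j}.$$
Since $\mathfrak h'(\sigma\mathcal H)=1/\varrho(\lambda^2(h-\mathcal P_2))$, the last term of the first line of (4.1) and the last two terms of the second line are products of $Y$ and $\mathcal P(X)$, with derivatives. We drop them and study
$$
\partial_t(G\dot Z)+\Theta\dot Z+\nabla q=f,\quad mq+\operatorname{div}Z=0\ \text{ in }\mathbb R^3_-,\qquad q=\mathcal A\zeta\ \text{ on }y_3=0,\tag{4.2}
$$
for flat $f$ and $Z$. Its weak form is
$$(\partial_t(G\dot Z)+\Theta\dot Z,Z')+b(Z,Z')=(f,Z'),\qquad b(Z,Z')=(m^{-1}\operatorname{div}Z,\operatorname{div}Z')+\langle\mathcal A\zeta,\zeta'\rangle .$$
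The form domain $\mathcal V=\{Z\in L^2:\operatorname{div}Z\in L^2,\ \zeta\in H^1\}$ does not depend on time. For $\xi\ge1$ and $Z\in\mathcal V$,
$$|\zeta|_0\lesssim\xi^{-1}|\zeta|_1+\xi^{1/2}\|Z\|+\xi^{-1/2}\|\operatorname{div}Z\|.\tag{4.3}$$
To see this, apply the divergence theorem to $e^{\xi y_3}\nu Z$, where $\nu$ is the part of $\zeta$ with frequencies at most $\xi$.

We assume that the coefficients are smooth and satisfy the following conditions.

**(C1)** $G^{\pm1}$, $\dot G$, $\Theta$, $(\lambda^{-2}m)^{\pm1}$, $\lambda^{-2}\dot m$ and the coefficients of $\mathcal A_0,\dot{\mathcal A}_0$ are bounded in $C^4_y$. The operator $\mathcal A_0$ is uniformly elliptic.

**(C2)** $\mathsf a=\mathsf a_0+\dot\beta$, where $\mathsf a_0$ and $\dot{\mathsf a}_0$ are bounded, and $\sigma\gtrsim1$ or $\mathsf a_0\gtrsim1$. The function $\mu(t)=\sum_{j\le2}\|(\lambda\partial_t)^j\beta\|_{C^1_y}$ satisfies $\mu\lesssim1$ and $\int_0^T\mu\,dt\lesssim\lambda\Lambda$.

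**(C3)** There are nondecreasing numbers $\kappa_l\ge1$ with $\kappa_0\le2$ and $\kappa_l\kappa_{l'}\le C_{l+l'}\kappa_{l+l'}$ such that all $(t,y)$-derivatives of the coefficients of order at most $l+4$ are bounded by $\lambda^{-C_l}\kappa_l$.

We say that a quantity has *weight* $l$ if it is bounded by $\lambda^{-C_l}\kappa_l$. Weights add under multiplication.

**Proposition 4.1.** *Assume (C1)–(C3) and $\sigma\gtrsim\lambda$. For flat $f\in C^\infty_tH^\infty$, system (4.2) has a unique flat solution $Z\in C_t^\infty H^\infty$, and*
$$\|Z\|_{L^\infty L^2}\le\lambda^{-C}\|f\|_{L^2L^2}.\tag{4.4}$$
*If $\|\partial_{t,y}^\alpha f\|_{L^\infty L^2}$ has weight $|\alpha|$ for every $\alpha$, then so does $\|\partial_{t,y}^\alpha Z\|_{L^\infty L^2}$.*

For fixed $\lambda$, Galerkin's method [20, Ch. 3, §8] gives a unique weak solution. The time-differentiated estimates of Section 4.3 apply to the Galerkin approximations, so $Z\in C^\infty_t\mathcal V$. The weak form then gives $q\in C_t^\infty H^1$ and the boundary condition. It remains to prove the bounds and the spatial regularity.

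### 4.2 The basic estimate: a normal form for the Rayleigh–Taylor term

*Step 1: high frequencies.* Put $|\zeta|_*^2=|\zeta|_0^2+\sigma|\zeta|_1^2$. Let $S$ be the projection onto frequencies at most $K_0/\lambda$, and set
$$\mathcal B=S\beta S,\qquad\mathcal A_1=\mathcal A-\dot{\mathcal B}.$$
For any function $\varphi$ we have $\varphi-S\varphi S=(1-S)\varphi+S\varphi(1-S)$. Since $\sigma\gtrsim\lambda$,
$$|\langle(\varphi-S\varphi S)\zeta,\zeta'\rangle|\lesssim(\lambda/K_0)^2\|\varphi\|_{C^1}|\zeta|_1|\zeta'|_1\lesssim\lambda K_0^{-2}\|\varphi\|_{C^1}|\zeta|_*|\zeta'|_* .$$
Apply this with $\varphi=\dot\beta$ and $\varphi=\ddot\beta$, and fix $K_0$ large. By (C2) and Gårding's inequality, $\mathcal A_1$ is bounded as a form in the norm $|\cdot|_*$, and
$$|\zeta|_*^2\lesssim\langle\mathcal A_1\zeta,\zeta\rangle+C|\zeta|_{-1/2}^2,\qquad|\langle\dot{\mathcal A}_1\zeta,\zeta\rangle|\lesssim(1+\mu/\lambda)|\zeta|_*^2.\tag{4.5}$$

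*Step 2: the modified energy.* Let $\mathcal E\nu$ solve $\operatorname{div}(G^{-1}\nabla\mathcal E\nu)=\mathcal E\nu$ with boundary value $\nu$. Let $\mathcal N\nu$ be the trace of $(G^{-1}\nabla\mathcal E\nu)_3$. By elliptic regularity, the following operators are uniformly bounded:
$$\mathcal E:H^{1/2}\to H^1,\qquad\mathcal E:H^{-1/2}\to L^2,\qquad\dot{\mathcal E}:H^{1/2}\to H^1_0,\qquad\mathcal N:H^{s+1}\to H^s\ \ (-\tfrac12\le s\le1).$$
Define $\zeta^\flat$ by $\langle\zeta^\flat,\nu'\rangle=(Z,\nabla\mathcal E\nu')$ for all $\nu'$. The divergence theorem gives $\zeta^\flat=\zeta+\mathcal E^*(mq)$, so that
$$|\zeta^\flat-\zeta|_{1/2}\lesssim\lambda^2\|q\|.\tag{4.6}$$
Set
$$\nu=\mathcal B\zeta^\flat,\qquad\theta=\mathcal E\nu,\qquad V=\dot Z+G^{-1}\nabla\theta,$$
$$E=(GV,V)+(mq,q)+\langle\mathcal A\zeta,\zeta\rangle-\langle\dot{\mathcal B}\zeta^\flat,\zeta^\flat\rangle+C_*|\zeta^\flat|_{-1/2}^2 .$$
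The third and fourth terms add up to $\langle\mathcal A_1\zeta,\zeta\rangle-\langle\dot{\mathcal B}(\zeta^\flat+\zeta),\zeta^\flat-\zeta\rangle$. By (4.6), the last pairing is $O\big((|\zeta^\flat|_{-1/2}+\lambda^2\|q\|)\lambda\|q\|\big)$. Thus, for $C_*$ large, (4.5) gives
$$E\sim\|V\|^2+\lambda^2\|q\|^2+|\zeta|_*^2 .$$
By (4.6), $|S\zeta^\flat|_*\lesssim E^{1/2}$. Since $\nu$ has frequencies $O(1/\lambda)$ and $\sigma\gtrsim\lambda$,
$$
\begin{gathered}
|\nu|_*+\|\theta\|\lesssim\mu E^{1/2},\qquad|\nu|_{1/2}+\|\nabla\theta\|\lesssim\mu\lambda^{-1/2}E^{1/2},\\
|\mathcal N\nu|_*+|\mathcal N\nu|_{1/2}\lesssim\mu\lambda^{-1}E^{1/2}.
\end{gathered}\tag{4.7}
$$
In particular, $\|\dot Z\|^2\lesssim(1+\mu/\lambda)E$. Differentiating the definition of $\zeta^\flat$ in time gives, for every $\nu'$,
$$(V,\nabla\mathcal E\nu')=\langle\dot\zeta^\flat+\mathcal N\nu,\nu'\rangle-(mq,\dot{\mathcal E}\nu')-(\theta,\mathcal E\nu').\tag{4.8}$$
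Hence $|\dot\zeta^\flat+\mathcal N\nu|_{-1/2}\lesssim E^{1/2}$. With (4.7) this yields
$$|\mathcal B\dot\zeta^\flat|_{1/2}\lesssim\mu\lambda^{-1}E^{1/2},\qquad|\dot\zeta^\flat|_{-1/2}\lesssim(1+\mu/\lambda)E^{1/2}.\tag{4.9}$$

*Step 3: the cancellation.* Write $\simeq$ for equality up to $O((1+\mu/\lambda)E+\|f\|^2)$. The usual energy identity, (4.5) and (4.6) give
$$\frac d{dt}\big[(G\dot Z,\dot Z)+b(Z,Z)\big]\simeq\langle\ddot{\mathcal B}\zeta,\zeta\rangle\simeq\langle\ddot{\mathcal B}\zeta^\flat,\zeta^\flat\rangle .$$
Therefore
$$\frac d{dt}\big[(G\dot Z,\dot Z)+b(Z,Z)-\langle\dot{\mathcal B}\zeta^\flat,\zeta^\flat\rangle\big]\simeq-2\langle\dot{\mathcal B}\zeta^\flat,\dot\zeta^\flat\rangle.\tag{4.10}$$
On the other hand,
$$\frac d{dt}\big[(GV,V)-(G\dot Z,\dot Z)\big]\simeq2(\ddot Z,\nabla\theta)+2(V,\nabla\dot\theta).\tag{4.11}$$
By the equation and (4.5)–(4.7),
$$(\ddot Z,\nabla\theta)\simeq-(\nabla q,G^{-1}\nabla\theta)=(q,\theta)-\langle\mathcal A_1\zeta+\dot{\mathcal B}\zeta,\mathcal N\nu\rangle\simeq-\langle\dot{\mathcal B}\zeta^\flat,\mathcal N\nu\rangle .$$
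Next, $\dot\theta=\mathcal E\dot{\mathcal B}\zeta^\flat+\mathcal E\mathcal B\dot\zeta^\flat+\dot{\mathcal E}\nu$. The last two terms contribute acceptable errors, by (4.9) and (4.7). For the first, use (4.8) with $\nu'=\dot{\mathcal B}\zeta^\flat$, which satisfies $|\nu'|_0+\lambda^{1/2}|\nu'|_{1/2}\lesssim\mu\lambda^{-1}E^{1/2}$. This gives
$$(V,\nabla\dot\theta)\simeq\langle\dot\zeta^\flat+\mathcal N\nu,\dot{\mathcal B}\zeta^\flat\rangle .$$
The right sides of (4.10) and (4.11) thus cancel. By (4.9), the derivative of $|\zeta^\flat|^2_{-1/2}$ is also acceptable. We conclude that
$$\dot E\lesssim(1+\mu/\lambda)E+\|f\|^2 .$$
Since $\int\mu/\lambda\lesssim\Lambda$, Grönwall's inequality gives $E\le\lambda^{-C}\|f\|_{L^2L^2}^2$. This proves (4.4), and the same bound for $\|\dot Z\|$, $\|q\|$ and $|\zeta|_1$.

### 4.3 Time derivatives

Let $b_0(Z)=\lambda^{-2}\|\operatorname{div}Z\|^2+\sigma|\zeta|_1^2$. Using (4.3) with $\xi$ a large power of $1/\lambda$, we get
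$$b_0(Z)\lesssim b(Z,Z)+\lambda^{-C}\|Z\|^2,\qquad|b(Z,Z)|+|\dot b(Z,Z)|\lesssim b_0(Z)+\lambda^{-C}\|Z\|^2.\tag{4.12}$$
Put $Z_j=\partial_t^jZ$ and $e_j=\|\dot Z_j\|^2+b_0(Z_j)$. We claim that $\sup_t e_j^{1/2}$ has weight $j$. The case $j=0$ was just proved.

For $j\ge1$, differentiate the weak form $j$ times and test with $\dot Z_j$. For $i<j$, write
$$b^{(j-i)}(Z_i,\dot Z_j)=\frac d{dt}b^{(j-i)}(Z_i,Z_j)-b^{(j-i+1)}(Z_i,Z_j)-b^{(j-i)}(Z_{i+1},Z_j).$$
Apart from the energy itself, the only terms quadratic in the top derivatives are multiples of $(\dot G\dot Z_j,\dot Z_j)$, $(\Theta\dot Z_j,\dot Z_j)$ and $\dot b(Z_j,Z_j)$. By (C1) and (4.12), these are bounded by $C_je_j+\lambda^{-C}e_{j-1}$. By the induction hypothesis, every other term is $e_j^{1/2}$ times a quantity of weight $j$. Hence
$$e_j(t)\le C_j\int_0^te_j+(\text{weight }j)^2,$$
where $C_j$ is independent of $\lambda$. Grönwall's inequality proves the claim.

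### 4.4 Div-curl analysis

We show by induction on $k$, and for fixed $k$ by induction on $j$, that
$$\|\partial_t^j\dot Z\|_{H^k}+\|\partial_t^jq\|_{H^k}+|\partial_t^j\zeta|_{k+1}\quad\text{has weight }j+k .$$
The case $k=0$ is Section 4.3. Let $k\ge1$. The first equation of (4.2) gives the bound for $q$. The elliptic equation $\mathcal A\zeta=q$ and $\sigma\gtrsim\lambda$ then give the bound for $\zeta$.

Let $\Pi$ be the orthogonal projection onto divergence-free fields tangent to $\{y_3=0\}$. It is bounded on $H^k$ and annihilates gradients, and
$$\|(1-\Pi)Y\|_{H^k}\lesssim\|Y\|+\|\operatorname{div}Y\|_{H^{k-1}}+|Y_3|_{k-1/2}.$$
Since $\operatorname{div}\dot Z=-\partial_t(mq)$ and $\dot Z_3=\dot\zeta$ on the boundary, the induction hypothesis bounds $(1-\Pi)\partial_t^j\dot Z$. For the other part we use
$$\Pi G\,\Pi\dot Z=\int_0^t\Pi(f-\Theta\dot Z)\,dt'-\Pi G(1-\Pi)\dot Z.\tag{4.13}$$
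The operator $\Pi G$ is invertible on the range of $\Pi$ in every $H^k$; inverting it means solving a Neumann problem. Thus (4.13) is a Volterra equation for $\Pi\dot Z$, uniquely solvable in $L^2$ and in $H^k$. So $\dot Z\in H^k$.

For $Y=\Pi Y$, tangential differentiation and the equations for the divergence and curl give
$$\|Y\|_{H^k}\le C_k\|\Pi GY\|_{H^k}+C_k\sum_{l=1}^k\|G\|_{C^l}\|Y\|_{H^{k-l}},$$
with $C_k$ depending only on (C1). Consequently,
$$\|\dot Z(t)\|_{H^k}\le C_k\int_0^t\|\dot Z\|_{H^k}+(\text{weight }k),$$
and Grönwall's inequality settles $j=0$. For $j\ge1$, differentiate (4.13) and use the bounds for smaller $j$. This completes the proof of Proposition 4.1. ∎

### 4.5 The incompressible case

**Proposition 4.2.** *Let $m=0$. Suppose that $G^{\pm1}$, $\Theta$, $\mathsf a$ and the coefficients of $\mathcal A_0$ are uniformly bounded with all their $(t,y)$-derivatives, that $\mathcal A_0$ is uniformly elliptic, and that $\sigma\gtrsim1$ or $\mathsf a\gtrsim1$. If $f=O_1(\delta)$ is flat, then (4.2) has a flat solution with $Z,\dot Z=O_\infty(\delta)$ and $\nabla q=O_1(\delta)$.*

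*Proof.* Use the divergence-free fields in $\mathcal V$, with $b(Z,Z')=\langle\mathcal A\zeta,\zeta'\rangle$. Now $|\zeta|_{-1/2}\lesssim\|Z\|$. So (4.12) holds with $b_0=|\zeta|_*^2$ and with a constant in place of $\lambda^{-C}$. Galerkin's method and Section 4.3 give a solution and uniform bounds for all $\|\partial_t^jZ\|+|\partial_t^j\zeta|_*$ in terms of time derivatives of $f$. The pressure is recovered from the weak form.

Gårding's inequality gives, uniformly in $\sigma$,
$$|\zeta|_s+\sigma|\zeta|_{s+2}\lesssim|\bar\nabla\mathcal A\zeta|_{s-1}+|\zeta|_0\qquad(s\ge\tfrac12).$$
Suppose that all time derivatives of $Z$ are controlled in $H^{k-1}$. Then those of $\nabla q$ are controlled in $H^{k-1}$, and those of $\zeta$ in $H^{k-1/2}$. The argument with (4.13) controls those of $Z$ in $H^k$. Hence for each $k$ there is $n$ such that
$$\|\dot Z\|_{L^\infty H^k}\lesssim\sum_{j\le n}\|\partial_t^jf\|_{L^1H^n}.\tag{4.14}$$

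We remove the time derivatives from the right side. Solving the Dirichlet problem for $q$ puts (4.2) in the form $\ddot Z=\mathcal L_1\dot Z+\mathcal L_2Z+F$. Here $F$ is the divergence-free projection of $G^{-1}f$, and $\mathcal L_1,\mathcal L_2$ are smooth, uniformly bounded families of operators on divergence-free $H^\infty$ fields. With $\partial_t^{-1}=\int_0^t$, the difference $Z-\partial_t^{-2}F$ solves the same equation with source $\mathcal L_1\partial_t^{-1}F+\mathcal L_2\partial_t^{-2}F$. This source has one more time derivative in $L^1H^\infty$. After $n$ repetitions, (4.14) gives $\|\dot Z\|_{L^\infty H^k}\lesssim\delta$.

The bounds for $\tau$-derivatives and for $\nabla q$ follow from the equation. ∎

## 5 Construction of approximate solutions

### 5.1 Slow and fast unknowns

For $U=(v,B,\psi,\phi)$, put
$$u=v+\nabla\phi,\qquad\check h=B-\partial_t\phi-\tfrac12|u|^2,\qquad r=\lambda\check h .$$
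We do not require $\operatorname{div}v=0$. The residuals are
$$
\begin{aligned}
R_1&=\partial_tv+\operatorname{curl}v\times u+\nabla B,\qquad R_2=\partial_t\psi-u^\psi\cdot N,\\
R_3&=\big(B-\tfrac12|v|^2+\tfrac12|\nabla\phi|^2\big)^\psi-g\psi-\mathfrak h(\sigma\mathcal H(\psi)),\\
R_4&=\lambda^2\mathcal F'(\lambda^2h)D_th+\operatorname{div}u,\qquad R_5=\phi^\psi .
\end{aligned}
$$
We call $R^s=(R_1,R_2,R_3)$ the slow residual and $R^f=(R_4,R_5)$ the fast residual. We have $R_1=D_tu+\nabla\check h$. With $\bar u=(u_1,u_2)^\psi$,
$$h^\psi-\mathfrak h(\sigma\mathcal H)=R_3-(\partial_t+\bar u\cdot\bar\nabla)R_5+R_2(\partial_3\phi)^\psi.\tag{5.1}$$
So (1.2) holds if all five residuals vanish. Expanding $R_4$ gives
$$
\begin{aligned}
R_4&=-\Box\phi+\operatorname{div}v+\lambda c^{-2}\partial_\tau B+\lambda Q-\lambda^2\mathcal F'\mathcal G'u_3,\\
Q&=\mathcal F_1\,r\,\partial_\tau r+\mathcal F'\,u\cdot\nabla r-c^{-2}u\cdot\partial_\tau u,
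\end{aligned}\tag{5.2}
$$
where $\mathcal F'=\mathcal F'(\lambda r-\lambda^2\mathcal G)$ and $\mathcal F_1=\int_0^1\mathcal F''(s\lambda r-\lambda^2\mathcal G)\,ds$.

Let $B_0=P+\frac12|w|^2$. The linearization of $R^s$ at $(w,B_0,\eta,0)$, with $\mathfrak h$ replaced by the identity, acts on $U'=(v',B',\psi')$ by
$$
\mathcal L^sU'=\begin{pmatrix}\partial_tv'+\operatorname{curl}v'\times w+\operatorname{curl}w\times v'+\nabla B'\\ \partial_t\psi'+\bar\nabla\cdot(\bar w\psi')-(v')^\eta\cdot N\\ (B'-w\cdot v')^\eta-\mathfrak a\psi'-\sigma\mathcal H'(\eta)\psi'\end{pmatrix},
$$
where $\bar w=(w_1,w_2)^\eta$. We also put $\mathcal L^f\phi'=(-\Box\phi',(\phi')^\eta)$.

*Truncation in depth.* The slow pressure need not be square integrable, so we cut it off. Suppose that $\operatorname{div}v=0$, that $\partial_tv+\nabla B=0$ below a strip, and that $\nabla B$ and $B^\eta$ are $O_p(\delta)$. Then $B=O_p(\delta)$ on every strip. Below a strip it is a Poisson extension, so the $L^2(\mathbb R^2)$ norm of $\nabla^jB$ at height $x_3$ gains a factor $\langle x_3\rangle^{-j}$. For large $\ell$, replace $(v,B)$ by
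$$\tilde v=v+\nabla\int_0^t\big(1-\chi(x_3/\ell)\big)B\,dt',\qquad\tilde B=\chi(x_3/\ell)B .$$
This leaves $\partial_tv+\nabla B$ and $\operatorname{curl}v$ unchanged, and changes nothing in $\{x_3>-\ell\}$. Moreover,
$$\tilde v-v=O_\infty(\ell^{-1/2}\delta),\qquad\operatorname{div}\tilde v=O_\infty(\ell^{-3/2}\delta),\qquad\tilde B=O_p(\ell^{1/2}\delta).\tag{5.3}$$

We use two more classes.

- $(v',B',\psi')\in\mathbf S(\delta)$ means that $v',\psi'=O_\infty(\delta)$, that $\operatorname{curl}v'$ is supported in a strip, that $\operatorname{div}v'=O_1(\lambda^{3/4}\delta)$ and $B'=O_1(\lambda^{-1/4}\delta)$, and that $B'=O_1(\delta)$ on every strip.
- $(R_1,R_2,R_3)\in\mathbf S^*(\delta)$ means that all components are $O_1(\delta)$ and $R_1$ is supported in a strip.

The vorticity of $w$ is transported, so it is supported in a strip. Below that strip $w$ is harmonic, and the mean value property gives
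$$|\partial^\alpha w|\lesssim\langle x_3\rangle^{-3/2}.\tag{5.4}$$

**Lemma 5.1.** *If $R\in\mathbf S^*(\delta)$ is flat, there is a flat $U'\in\mathbf S(\delta)$ with $\mathcal L^sU'=R$.*

*Proof.* Impose $\operatorname{div}v'=0$. Let $X$ be the flow of $w$, and let $\mathsf d$ be the Jacobian of its horizontal part on $y_3=0$. Put
$$\dot Z=DX^{-1}(v'\circ X),\qquad q=(B'-w\cdot v')\circ X,\qquad\tilde\zeta=\mathsf d\,(\psi'\circ X).$$
The first equation becomes the first equation of (4.2), with $\rho_0=1$. The second says that $\tilde\zeta=Z_3+\int_0^t\mathsf d\,(R_2\circ X)$. The third becomes $q=\mathcal A\tilde\zeta+R_3\circ X$, where $\mathcal A$ is the operator with quadratic form $\langle(\mathfrak a+\sigma\mathcal H'(\eta))\psi',\psi'\rangle$.

Thus $q=\mathcal AZ_3+f_b$ on the boundary, with $f_b=O_1(\delta)$. Subtract $\chi(y_3)f_b$ from $q$ and apply Proposition 4.2, whose hypotheses follow from (H2). We obtain $v',\psi'=O_\infty(\delta)$ and $\nabla B',(B')^\eta=O_1(\delta)$.

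Below the supports of $R_1$ and $\operatorname{curl}w$, the vorticity of $v'$ solves a homogeneous transport equation. So it is supported in a strip, below which $\partial_tv'+\nabla B'=0$. Truncate at depth $\ell=\lambda^{-1/2}$ and use (5.3). ∎

### 5.2 The interaction estimates

Let $(v_0,\tilde B_0)$ be the truncation of $(w,B_0)$ at depth $\ell=1/\lambda$, and put $U_0=(v_0,\tilde B_0,\eta,\phi^\lambda)$. We call $U$ *admissible* if it is $U_0$ plus an element of $\mathbf S(\lambda\Lambda)$ plus an element of $\mathbf F(\lambda^{1/2})$. By Lemma 3.2 and (5.3), an admissible $U$ satisfies
$$u=w+\nabla\phi^\lambda+O_\infty(\lambda^{1/2}),\qquad r=-\partial_\tau\phi^\lambda+O_\infty(\lambda^{1/2}),\qquad\psi=\eta+O_\infty(\lambda\Lambda).\tag{5.5}$$
On every strip it also satisfies
$$v-w=O_\infty(\lambda\Lambda),\qquad B-B_0=O_1(\lambda\Lambda),\qquad\nabla\phi=O_1(\lambda\Lambda)\cap O_2(\lambda^{1/2}).\tag{5.6}$$

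**Lemma 5.2.** *We have $R^s(U_0)\in\mathbf S^*(\lambda\Lambda)$ and $R^f(U_0)\in\mathbf F^*(\lambda^{1/2})$.*

*Proof.* The slow residuals are $\operatorname{curl}w\times\nabla\phi^\lambda$, $-(\nabla\phi^\lambda)^\eta\cdot N$ and $\frac12(|\nabla\phi^\lambda|^2)^\eta+O_\infty(\lambda^2)$. They are $O_1(\lambda\Lambda)$ by the decay on strips.

Next, $R_5=0$. In (5.2), the term $\Box\phi^\lambda$ is covered by Lemma 3.2. By (5.3), applied also to $\partial_tB_0$, both $\operatorname{div}v_0$ and $\lambda\partial_\tau\tilde B_0$ are $O_\infty(\lambda^{3/2})$. The gravity term is $O_\infty(\lambda^2)$. Each term of $Q$ contains a factor $\partial r$ or $\partial_\tau u$, which is a derivative of $\phi^\lambda$ plus $O_\infty(\lambda^{1/2})$. The $L^\infty$ decay of $\phi^\lambda$ gives $Q=O_1(\lambda^{1/2})$. ∎

**Lemma 5.3.** *Let $U$ be admissible. Let $\phi'\in\mathbf F(\delta)$ with $\delta\le\lambda^{1/2}$, and $U'\in\mathbf S(\delta')$ with $\delta'\le\lambda\Lambda$. Then:*

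1. $R^f(U+\phi')-R^f(U)-\mathcal L^f\phi'\in\mathbf F^*(\lambda^{3/8}\delta)$;
2. $R^s(U+\phi')-R^s(U)\in\mathbf S^*(\lambda^{1/2}\delta)$;
3. $R^s(U+U')-R^s(U)-\mathcal L^sU'\in\mathbf S^*(\lambda\Lambda\delta')$;
4. $R^f(U+U')-R^f(U)\in\mathbf F^*(\lambda^{-1/4}\delta')$.

*Proof.* (1) The increment of $(u,r)$ is $(\nabla\phi',-\partial_\tau\phi')+O_\infty(\lambda\delta)$. By (5.5), the increment of $Q$ consists of $O_\infty(\lambda^{1/2}\delta)$ terms and of products of derivatives of $\partial\phi'$ with derivatives of $\phi^\lambda$ or $w$. The products with $\phi^\lambda$ are $O_1(\lambda^{1/2}\delta)$, by its $L^\infty$ decay. The products with $w$ are $O_2(\lambda^{3/8}\delta)$, by (5.4) and
$$\|\langle x_3\rangle^{-3/2}f\|\le\|\langle x_3\rangle^{-2}f\|^{3/4}\|f\|^{1/4}.$$
The gravity term changes by $O_\infty(\lambda^2\delta)$. Finally, $(\phi')^\psi-(\phi')^\eta=O_2(\lambda\Lambda\cdot\lambda^{1/2}\delta)$.

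(2) Every term is a bounded factor times $\nabla\phi'$ restricted to a strip, where $\nabla\phi'=O_2(\lambda^{1/2}\delta)$.

(3) Expand the traces about $x_3=\eta$. Apart from an $O_\infty(\lambda^2\delta')$ contribution of $\mathfrak h$, each remaining term lives on a strip. It contains a factor from $U'$ and a second factor from $U'$, from $\psi-\eta$ or from (5.6). The residuals are linear in $B$, so at least one of these two factors is controlled in $O_\infty$. The product is $O_1(\lambda\Lambda\delta')$.

(4) In (5.2), $\operatorname{div}v'$ and $\lambda\partial_\tau B'$ are $O_1(\lambda^{3/4}\delta')$. The increments of $u$ and $r$, and hence that of $Q$, are $O_1(\delta')$. The increment of $R_5$ is $\psi'$ times an average of $\partial_3\phi$, which is $O_2(\lambda^{1/2}\delta')$ by (5.6). ∎

### 5.3 The initial layer

Fix $C$ such that $\Omega^+=\{x_3\le\psi_0+C\lambda\}$ contains both $\Omega_*$ and $\Omega_0$.

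**Lemma 5.4.** *There is an admissible $U$ that takes the initial data in (H1), has residuals that are flat on $\Omega^+$, and satisfies the bounds of Lemma 5.2.*

*Proof.* We first construct a formal power series in $\tau$ on $\Omega^+$. Take $B=\tilde B_0+\chi_1(x_3)B_1(t,x')$, where $B_1$ is the function of $(v,\psi,\phi)$ defined by $R_3=0$. The equations $R_1=R_2=R_4=0$ then read
$$
\begin{aligned}
\partial_\tau v&=-\lambda(\operatorname{curl}v\times u+\nabla B),&\partial_\tau\psi&=\lambda u^\psi\cdot N,\\
\partial_\tau\phi&=-r+\lambda B-\tfrac\lambda2|u|^2,&\partial_\tau r&=-\operatorname{div}u/\mathcal F'-\lambda u\cdot\nabla r+\lambda^2\mathcal G'u_3 .
\end{aligned}
$$
At $\tau=0$ prescribe
$$\psi=\psi_0^\lambda,\qquad r=r_0^\lambda,\qquad\phi=\phi_0-\chi_1\,\phi_0^{\psi_0^\lambda},\qquad v=u_0^\lambda-\nabla\phi .$$
This determines all Taylor coefficients. By compatibility, the left side of (5.1) vanishes as a formal series. Since $R_5|_{t=0}=0$, so does $R_5$.

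By induction, in every $H^k$, the coefficients of $v-v_0$ and $\psi-\eta$ are $O(\lambda)$, and those of $B_1$ are $O(1)$. The coefficients of $v-v_0$ are supported in a fixed strip. Since $\lambda\tilde B_0=O_\infty(\lambda^{1/2})$, the coefficients of $(\phi,r)$ satisfy $\partial_\tau\phi=-r$ and $\partial_\tau r=-\Delta\phi$ up to $O(\lambda^{1/2})$. By Lemma 3.2, those of $(\phi^\lambda,-\partial_\tau\phi^\lambda)$ satisfy the same relations up to $O(\lambda)$. In the layer $\Omega^+\setminus\Omega_*$, of width $O(\lambda)$, we have used Taylor's formula for the extended functions. Thus the coefficients of $\phi-\phi^\lambda$ are $O(\lambda^{1/2})$.

Borel's lemma realizes these differences by functions supported in $\tau\le1$, with the same uniform bounds. Their time support has length $\lambda$, so they belong to $\mathbf S(\lambda)$ and $\mathbf F(\lambda^{1/2})$. For the same reason, $\mathcal L^s$ and $\mathcal L^f$ map them into $\mathbf S^*(\lambda)$ and $\mathbf F^*(\lambda^{1/2})$. Lemmas 5.2 and 5.3 finish the proof. ∎

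### 5.4 The iteration

**Proposition 5.5.** *For every $M$ there is an admissible $U$ that takes the initial data in (H1), and whose residuals are flat and $O_\infty(\lambda^M)$ on $\{x_3\le\psi\}$.*

*Proof.* Let $\delta_n=\lambda^{1/2+n/5}$. Suppose that the residuals are flat and that
$$R^f\in\mathbf F^*(\delta_n),\qquad R^s\in\mathbf S^*(\lambda^{1/2}\Lambda\delta_n).$$
For $n=0$ this is Lemma 5.4. By Lemma 3.3, there is a flat $\phi'\in\mathbf F(\delta_n)$ with $\mathcal L^f\phi'=-R^f$. By parts (1) and (2) of Lemma 5.3, adding it reduces the fast residual to $\mathbf F^*(\lambda^{3/8}\delta_n)$ and keeps the slow residual in its class.

By Lemma 5.1, there is a flat $U'\in\mathbf S(\lambda^{1/2}\Lambda\delta_n)$ that cancels the new slow residual to first order. By parts (3) and (4), adding it leaves
$$R^s\in\mathbf S^*(\lambda^{3/2}\Lambda^2\delta_n),\qquad R^f\in\mathbf F^*(\lambda^{1/4}\Lambda\delta_n).$$
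This is the hypothesis for $n+1$. After finitely many steps, the residuals are $O_\infty(\lambda^M)$ on $\mathcal D$.

Above $\mathcal D$, all derivatives of the interior residuals are bounded by a fixed power of $1/\lambda$. Since $\psi-\eta=O(\lambda\Lambda)$, Taylor's formula of high order extends the estimate to $\{x_3\le\psi\}$. ∎

## 6 Existence and the incompressible limit

Let $[\,\cdot\,]_s$ be the norm of $H^s((-\infty,T)\times\mathbb R^3_-)$, used for functions that vanish for $t<0$. For $\mathcal P_2$ we use the corresponding boundary norm.

### 6.1 The approximate flow map

Take $U$ from Proposition 5.5, and let $X^a$ be the flow of $u+\chi_1R_2e_3$. It maps $\mathbb R^3_-$ onto $\{x_3<\psi\}$. Along it,
$$\frac d{dt}\log\big(J\varrho(\lambda^2(\check h-\mathcal G))\big)=O_\infty(\lambda^M).$$
Together with (5.1), this shows that $\mathcal P(X^a)$ is flat and that
$$[\mathcal P(X^a)]_s\lesssim\lambda^{M-s-2}.\tag{6.1}$$

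We claim that there are fixed integers $d$ and $n_0$ with the following property. If $W$ is smooth and flat and $[W]_{2d}\le\lambda^{n_0}$, then $X=X^a+W$ satisfies (C1)–(C3), with $\kappa_l=1+[W]_{l+d}$.

Condition (C1) follows from $u=O_\infty(1)$ and the identity $\lambda^2\mathcal F'\dot h=-\dot J/J$. Condition (C3) follows from the Sobolev, Moser and interpolation inequalities, since each time derivative of $X^a$ costs at most a factor $1/\lambda$.

For (C2), put $u'=u-w$. By (5.5) and (5.6), $u'$ is both $O_\infty(1)$ and $O_1(\lambda\Lambda)$ on strips. If $n_0$ and $M$ are large, the smallness of $\mathcal P_1$ gives
$$\mathsf a=\frac{\mathbf n}{\rho\,\mathsf j}\cdot\Big(\frac d{dt}(u\circ X^a)+ge_3\Big)+O(\lambda^2)\qquad\text{in }C^2_{t,y'} .$$
Define
$$\mathsf a_0=\frac{\mathbf n}{\rho\,\mathsf j}\cdot(\partial_tw+w\cdot\nabla w+ge_3)\circ X^a,\qquad\beta_1=\frac{\mathbf n}{\rho\,\mathsf j}\cdot(u'\circ X^a).$$
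Then $\mathsf a-\mathsf a_0-\dot\beta_1$ is a bounded multiple of $u'\circ X^a$, up to $O(\lambda^2)$. So
$$\beta=\beta_1+\int_0^t(\mathsf a-\mathsf a_0-\dot\beta_1)\,dt'$$
satisfies the bounds in (C2). The tangential gradient of $P-gx_3$ on $\{x_3=\eta\}$ is $O(\sigma)$. Hence $\rho\,\mathsf j\,\mathsf a_0=|N|\mathfrak a+O(\sigma+\lambda\Lambda)$, and (H2) gives the alternative in (C2).

Every correction after the first step of Proposition 5.5 is smaller by a positive power of $\lambda$. So, for $\lambda$ small depending on $M$, the constants in (C1) and (C2) do not depend on $M$. Neither do the exponents in Proposition 4.1.

### 6.2 Nash–Moser iteration

Put $\mathcal R(W)=\mathcal P(X^a+W)$. For $W$ as above, solve
$$\partial_t(G\dot Z)+\Theta\dot Z+\nabla q=-\mathcal R_1(W),\qquad mq+\operatorname{div}Z=0,\qquad q-\mathcal A\zeta=-\mathcal R_2(W),$$
and set $Y=Y(W)=DX\,Z/\rho_0$. Subtracting $y_3\chi(y_3)\,m\,\mathcal R_2(W)e_3$ from $Z$ reduces this system to (4.2).

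Enlarge $d$ if necessary, and fix an even $s\ge20(d+1)$. By Proposition 4.1, (4.1) and Taylor's formula, there is $K=\lambda^{-C_s}$ such that
$$
\begin{gathered}
[\mathcal R(W)]_s+[Y]_s\le K(1+[W]_{s+d}),\qquad[Y]_0\le K[\mathcal R(W)]_d,\\
[\mathcal R(W+Y')]_d\le K\big([\mathcal R(W)]_{2d}[Y]_{2d}+[Y'-Y]_{2d}+[Y']_{2d}^2\big)
\end{gathered}\tag{6.2}
$$
whenever $[W]_{2d}$ and $[Y']_{2d}$ are at most $\lambda^{n_0}$.

Let $\mathsf S_\vartheta$ be convolution at scale $1/\vartheta$ with a kernel in $C_c^\infty(\{t>0,\,y_3>0\})$ of integral one, whose moments of orders $1,\dots,s$ vanish. It acts on functions on $(-\infty,T)\times\mathbb R^3_-$, preserves vanishing for $t<0$, and has the usual smoothing properties. Let $\vartheta_0\ge K^6\lambda^{-n_0}$ be any power of $1/\lambda$. Define
$$\vartheta_{n+1}=\vartheta_n^{3/2},\qquad W_0=0,\qquad W_{n+1}=W_n+\mathsf S_{\vartheta_n}Y_n,\qquad Y_n=Y(W_n).$$
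Put $\varepsilon_n=[\mathcal R(W_n)]_d$ and $H_n=1+[W_n]_{s+d}$. We prove by induction that
$$\varepsilon_n\le\vartheta_n^{-10(d+1)},\qquad H_n\le\vartheta_n^{2(d+1)}.$$
For $n=0$, this follows from (6.1) if $M$ is large. Assume it up to step $n$. Interpolation gives
$$[Y_n]_{s/2}\lesssim K(\varepsilon_nH_n)^{1/2}\le K\vartheta_n^{-4(d+1)},$$
so the smallness conditions in (6.2) persist. Next,
$$H_{n+1}\le(1+CK\vartheta_n^d)H_n\le\vartheta_n^{3(d+1)}.$$
Finally, $[Y_n]_{2d}+[\mathcal R(W_n)]_{2d}\lesssim K\varepsilon_n^{9/10}H_n^{1/10}$. Therefore
$$\varepsilon_{n+1}\lesssim K^3\big(\varepsilon_n^{9/5}H_n^{1/5}+\vartheta_n^{2d-s}H_n\big)\le2K^3\vartheta_n^{-16(d+1)},$$
which closes the induction.

Thus $W_n$ converges in $[\,\cdot\,]_{s/2}$ to a solution of $\mathcal P(X^a+W)=0$, with $[W]_{s/2}\le\vartheta_0^{-1}$.

### 6.3 End of the proof of Theorem 1.1

Given $k$, choose $s$ and then $\vartheta_0$ large. Then $X=X^a+W$ is a diffeomorphism onto the region below a graph. Its Eulerian variables take the prescribed data and differ from those of $U$ by $O(\lambda)$ in $H^k$. Hence (5.5) gives (1.4), and Lemma 3.2 gives the $W^{k-2,\infty}$ bound.

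In the interior, the system for $(u,\check h)$ is symmetric hyperbolic with speeds at most $2/\lambda$, and zero is a solution. By finite propagation speed, $(u,\check h)=0$ for $x_3\le-C-2t/\lambda$. This region contains all points where $\mathcal G\ne gx_3$, so the solution solves (1.2).

For uniqueness, suppose that a second solution, with flow map $X+Y$, agrees with ours up to time $t_0$. By finite propagation speed, it also solves the truncated system for a short time after $t_0$. Taylor's formula, (4.1) and the a priori estimate (4.4) give, on $(-\infty,t)$ with $t$ close to $t_0$,
$$[Y]_0\le C_\lambda[Y]_d^2\le C_\lambda[Y]_0[Y]_{2d}.$$
Since $[Y]_{2d}\to0$ as $t\downarrow t_0$, the solutions agree beyond $t_0$. ∎

## 7 Instability for smaller surface tension

We prove Theorem 1.2 by logarithmic convexity, a method familiar from elastodynamics [17].

### 7.1 Two families of data

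Take the profile $(0,r_0,0)$, with $r_0$ odd in $x_3$ and $\partial_3r_0(0)>0$. Then (H2) holds with $w=0$, $\eta=0$ and $\mathfrak a=g$. Lemma A.1(a) gives a first family of data. For it, $\mathsf a\le-c_1/\lambda$ near $y'=0$ at $t=0$, with $c_1>0$. Put
$$\xi_*=(\lambda\sigma)^{-1/2},\qquad\gamma=(\xi_*/\lambda)^{1/2},\qquad\text{so that}\qquad\xi_*\ge\lambda^{-1},\quad\lambda\gamma=\lambda^{-\epsilon/4}.$$
Let $\xi=c_2\xi_*$, let $\chi_2(y')$ be a cutoff near $0$, and define
$$\Psi=\chi_2(y')\chi(\xi y_3)\cos(\xi y_1),\qquad Z_*=(\partial_3\Psi,\,0,\,-\partial_1\Psi).$$
Then $\operatorname{div}Z_*=0$ and $\|Z_*\|^2\sim\xi$. For $c_2$ small, at $t=0$,
$$b(Z_*,Z_*)\le C\sigma\xi^4-C^{-1}\lambda^{-1}\xi^2\le-c_3\gamma^2\|Z_*\|^2 .$$

The second family has the same Lagrangian density $\rho_0$ and the flow map $X+DX\,Z/\rho_0$, where
$$(Z,\dot Z)|_{t=0}=e^{-\Lambda^2}(Z_*,\,2c_4\gamma Z_*)$$
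up to the corrections of Lemma A.1(b). It is compatible and $O(\lambda^\infty)$-close to the first family, so it satisfies (H1) with the same profile. Define
$$I=(GZ,Z),\qquad\mathsf E=(G\dot Z,\dot Z)+b(Z,Z),\qquad\mathsf y=(GZ,\dot Z)/I .$$
If $c_4$ is small and the corrections are small enough, then
$$\mathsf E(0)<0,\qquad\mathsf y(0)\ge\tfrac32c_4\gamma,\qquad e^{-3\Lambda^2}\le I(0)\le e^{-\Lambda^2}.$$

We show that, for a suitable $k$, every $A$ and all small $\lambda$, the two data cannot both have solutions bounded by $A$ in $H^k$ on $[0,\lambda]$. Choosing the worse datum for each $\lambda$ then proves the theorem.

### 7.2 Growth of the difference

Suppose that both solutions are bounded by $A$. From now on constants may depend on $A$, but exponents do not. By finite propagation speed, $Z$ is supported in a strip. There the equations give (C1) for the first solution, together with $\mathsf a=O(\lambda^{-1})$ and $\dot{\mathsf a}=O(\lambda^{-2})$. Using (4.3) with frequency a large multiple of $\xi_*$, we get
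$$b_0(Z)\lesssim b(Z,Z)+C\gamma^2I,\qquad|\dot b(Z,Z)|\lesssim\lambda^{-1}\big(b_0(Z)+\gamma^2I\big).\tag{7.1}$$

Let $[0,t_*]$ be the largest interval on which
$$t\le c_5\lambda,\qquad I\le\lambda^n,\qquad\mathsf E\le\gamma^2I,\qquad\mathsf y\ge c_4\gamma .$$
Here $n$ is large and $c_5$ is small. On this interval, (7.1) gives $\|\dot Z\|^2+b_0(Z)\lesssim\gamma^2I$.

Write the interior equation as $\ddot X+DX^{-\top}\nabla(h+gX_3)=0$, and subtract the equations for the two solutions. By (4.1), $Z$ solves (4.2) with interior and boundary sources that are quadratic in spatial derivatives of $Z$. Their pairings with $Z$ and $\dot Z$ are bounded by $\lambda^{-C}\|(Z,\dot Z)\|_{H^5}^3$. Interpolating between $L^2$ and $H^{30}$, this is at most $\lambda^{-C'}I^{5/4}$. We fix $n$ so large that it is at most $I$, and take $k=n+32$.

Testing with $\dot Z$ and with $Z$ now gives
$$\dot{\mathsf E}\lesssim\lambda^{-1}\gamma^2I,\qquad\frac d{dt}(GZ,\dot Z)=2(G\dot Z,\dot Z)-\mathsf E+O(\gamma I),\qquad\dot I=(2\mathsf y+O(1))I .$$
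In particular $\dot I\ge c_4\gamma I$, so $\int_0^tI\lesssim I(t)/\gamma$. Hence
$$\mathsf E\le C\lambda^{-1}\gamma I=o(\gamma^2I).$$
By the Cauchy–Schwarz inequality, $(G\dot Z,\dot Z)\ge\mathsf y^2I$. Therefore
$$\dot{\mathsf y}\ge-\mathsf E/I-C\gamma\ge-C\gamma/\lambda .$$
For $c_5$ small, the conditions on $\mathsf E$ and $\mathsf y$ thus hold strictly at $t_*$. Also $I(t)\ge e^{-3\Lambda^2+c_4\gamma t}$ and $\lambda\gamma\gg\Lambda^2$, so $t_*<c_5\lambda$. It follows that $I(t_*)=\lambda^n$.

At time $t_*$ we have
$$-C\lambda^{-1}|\zeta|_0^2\le b(Z,Z)=\mathsf E-(G\dot Z,\dot Z)\le-\tfrac12c_4^2\gamma^2I .$$
By the trace inequality and interpolation,
$$\xi_*I=\lambda\gamma^2I\lesssim|\zeta|_0^2\lesssim\|Z\|^{2-1/n}\|Z\|_{H^n}^{1/n}\lesssim I^{1-1/(2n)} .$$
Thus $\lambda^{-1}\le\xi_*\lesssim\lambda^{-1/2}$, which is false for small $\lambda$. ∎

## Appendix A: Compatible initial data

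**Lemma A.1.**

*(a) For every profile and every $\sigma=\sigma(\lambda)\in(0,1]$, there are data satisfying (H1) with $\psi_0^\lambda=\psi_0$.*

*(b) Take such data with $\psi_0=0$. Perturb $(X,\dot X)|_{t=0}$ by fields supported in a fixed ball, with $H^k$ norms at most $e^{-\Lambda^2}\lambda^{-C_k}$, and keep $\rho_0$ fixed. For any $n$, compatibility can be restored by corrections that vanish on $y_3=0$, obey bounds of the same type, and have norm at most $e^{-\Lambda^2}\lambda^n$ in $H^1\times L^2$.*

*Proof.* (a) Let $\mathsf D=\lambda D_t$ and $r=\lambda\check h$. The equations give
$$\mathsf Du=-\nabla r,\qquad\mathsf Dr=-\operatorname{div}u/\mathcal F'+\lambda^2gu_3,\qquad[\mathsf D,\nabla]=-\lambda\nabla u\cdot\nabla,$$
and $\mathsf D\psi=\lambda u_3$ on the surface. The $j$-th compatibility condition is
$$\mathsf D^j\big(r-\lambda g\psi-\lambda\mathfrak h(\sigma\mathcal H)\big)=0 .$$
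For even $j$, its left side is a nonvanishing multiple of $\partial_3^jr$. For odd $j$, it is a nonvanishing multiple of $N\cdot\partial_3^ju$. This holds up to terms involving only $\psi$ and tangential derivatives of the traces of $\partial_3^i(u,r)$ with $i<j$. For $j\ge1$, the multiple depends only on $\psi$ and the trace of $r$.

The conditions depend smoothly on $\lambda$ and $\sigma$, and at $\lambda=0$ they are those of a profile. They can therefore be solved successively for these normal derivatives, with compactly supported corrections of size $O(\lambda)$. Borel's lemma gives the data.

(b) Add $f_j(y')y_3^{j+1}e_3$ to $X(0)$ for even $j$, and $f_j(y')y_3^je_3$ to $\dot X(0)$ for odd $j$. Since $\rho=\rho_0/J$ and $J$ is affine in $\partial_3X$, the triangular structure in (a) determines the $f_j$ successively. They are compactly supported, and $|f_j|_k\le e^{-\Lambda^2}\lambda^{-C_{j,k}}$.

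Multiply the $j$-th term by $\chi(y_3/\lambda^{n_j})$. If $n_j$ is large enough, its norm in $H^{j+1}\times H^j$ is at most $2^{-j-1}e^{-\Lambda^2}\lambda^n$. The sum of these terms has the required properties. ∎
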